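\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfj}{\mathfrak{j}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\wV}{\widetilde{V}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\pr}{pr}
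\DeclareMathOperator{\nInd}{n-Ind}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Depth preserving property via Plancherel measures]
{Depth preserving property of the local Langlands correspondence for quasi-split classical groups via Plancherel measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Oi's theorem that, for a quasi-split classical group over a $p$-adic field with $p$ large, the depth of an $L$-parameter is the largest depth occurring in its $L$-packet.
The proof works for every odd $p$, and it shows that all members of the packet have this depth.
It rests on a direct evaluation of a Plancherel measure as a determinant, and uses neither character expansions nor orbital integrals.
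\end{abstract}

\maketitle

\section{Introduction}
Let $\bfH$ be a quasi-split symplectic, special orthogonal, or unitary group over a $p$-adic field $F$.
By the work of Arthur \cite{Art13} and Mok \cite{Mok15}, the irreducible smooth representations of $H=\bfH(F)$ fall into finite $L$-packets $\Pi_{\phi}^{\bfH}$ indexed by $L$-parameters $\phi$.
On each side of this \textit{local Langlands correspondence}, wild ramification is measured by a number called the \textit{depth}.
It is defined by the Moy--Prasad filtrations for a representation, and by the upper ramification filtration for a parameter.

For general linear groups the two depths agree (\cite{Yu09, ABPS16}).
For symplectic and special orthogonal groups with $p$ large, Ganapathy and Varma showed that no member of a tempered $L$-packet is deeper than its parameter (\cite[Corollary 10.6.4]{GV17}).
Building on their work, Oi obtained the following:

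\begin{thm}[{\cite{Oi23}}]\label{thm:Oi}
Suppose that $p>2n+2$ if $\bfH=\Sp_{2n}$ or $\SO_{2n+1}$, that $p>2n+1$ if $\bfH=\SO_{2n}$, and that $p>N+1$ if $\bfH=\U_{E/F}(N)$.
Then every $L$-parameter $\phi$ of $\bfH$ satisfies
\[
\max\bigl\{\depth(\pi) \,\big\vert\, \pi \in \Pi_{\phi}^{\bfH}\bigr\}=\depth(\phi).
\]
\end{thm}

For unitary groups he also showed that the depth is constant on each packet.
The purpose of this paper is to give a simpler proof of these results.
It yields a stronger statement at no extra cost:

\begin{thm}[Theorem \ref{thm:main-non-temp}]\label{thm:mainintro}
Suppose that $p\neq2$.
For every $L$-parameter $\phi$ of $\bfH$ and every $\pi\in\Pi_{\phi}^{\bfH}$, we have
\[
\depth(\pi)=\depth(\phi).
\]
\end{thm}

Let us first recall the method of \cite{GV17} and \cite{Oi23}.
There the depth is recovered as the radius of validity of the local character expansion, and the radii for $\bfH$ and for a twisted general linear group are compared through the endoscopic character relation.
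This requires DeBacker's homogeneity theorem, its twisted version due to Adler and Korman, DeBacker's parametrization of nilpotent orbits, the compatibility of transfer with semisimple descent, and a computation of the descent of Moy--Prasad cosets.
The lower bounds on $p$ come from these tools, and the two inequalities are proved separately.

We use none of these tools.
Instead, we regard $\GL_{k}\times\bfH$ as a Levi subgroup of a larger classical group, and compute the \textit{Plancherel measure} $\mu(z,\rho\boxtimes\pi)$ in two ways.
Suppose that $\pi$ is tempered of depth $r>0$, and let $\alpha$ be an element of the Lie algebra of $H$ representing a minimal $K$-type of $\pi$.
We take for $\rho$ a supercuspidal representation of $\GL_{k}$ whose depth $s$ is slightly less than $r$.
\begin{enumerate}
\item
By the normalization of intertwining operators in \cite{Art13} and \cite{Mok15}, $\mu(z,\rho\boxtimes\pi)$ is given by a Swan conductor, hence by the slopes $r_{i}$ of $\phi$.
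\item
By applying the intertwining operators to one explicit function, we find that $\mu(z,\rho\boxtimes\pi)$ is the absolute value of a determinant, and hence is given by the eigenvalues $\lambda_{j}$ of $\alpha$.
\end{enumerate}
The outcome is the identity
\[
\prod_{i}\max\{1,q^{r_{i}-s}\}=\prod_{j}\max\{1,|\lambda_{j}|q^{-s}\}.
\]
As $\max_{j}|\lambda_{j}|=q^{r}$, both inequalities follow on letting $s$ tend to $r$.
The formula quoted in (1) is a deep result, but it is one of the steps in the construction of the correspondence, so it is already behind the statement of Theorem \ref{thm:Oi}.
It makes no reference to Moy--Prasad filtrations.
The link with the depth is step (2), which we prove by elementary means.

We now describe the sources of the argument and some related results.
The idea of obtaining a conductor of pairs by computing a Plancherel measure with types is due to Bushnell, Henniart and Kutzko, who treated general linear groups on the basis of Shahidi's formula (\cite{BHK98}; see also \cite{Lap20}).
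Bushnell and Henniart used such conductors to read off ramification in \cite{BH17}.
Our support computation is a variant of the usual intertwining argument for split strata (cf.\ \cite{BK93}), and the change of variables which follows it goes back to Harish-Chandra.
The point of the present paper is that a single abelian character is enough to detect the depth, so that no construction of types for $H$ is needed.

Some cases of Theorem \ref{thm:mainintro} beyond \cite{Oi23} are accessible by much longer routes, which also give much finer information.
For odd $p$, reducibility points were computed from types by Lust and Stevens in depth zero (\cite{LS20}), and by Blondel, Henniart and Stevens for symplectic groups (\cite{BHS18}); the latter paper describes the parameters of cuspidal representations on wild inertia.
Cotner and Feng have proved that the Fargues--Scholze correspondence for a tame group preserves depth when $p$ does not divide the order of the Weyl group (\cite{CF26}).
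This carries over to the classical groups for which the two correspondences are known to agree (see \cite[Section 1.2]{CF26}).
For a general conjecture relating minimal $K$-types to parameters, see \cite{CDT25}.

We remark that Theorem \ref{thm:mainintro} is false for $p=2$, although the formula in (1) remains true.
Indeed, the simple supercuspidal representations of $\Sp_{2}(\Q_{2})$ have depth $\frac{1}{2}$, while their parameters have depth $\frac{1}{3}$ (cf.\ \cite{GR10}).

This paper is organized as follows.
Section \ref{sec:pre} fixes the setting and states the results which we quote.
Section \ref{sec:det} contains the computation of the Plancherel measure.
In Section \ref{sec:eval}, we choose $\rho$ and deduce the theorem.

\setcounter{tocdepth}{2}
\tableofcontents

\medbreak
\noindent{\bfseries Notation.}\quad
Throughout, $F$ is a finite extension of $\Q_{p}$ with $p$ odd, $\varpi$ is a uniformizer of $F$, and $q$ is the order of its residue field.
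The absolute value on $\overline{F}$ is normalized by $|\varpi|=q^{-1}$.
We let $E$ be the quadratic extension of $F$ attached to $\bfH$ in the unitary case, and put $E=F$ otherwise.
Its ramification index over $F$ is $e\in\{1,2\}$, and its residue field has order $q_{E}$.
We fix a character $\psi$ of $F$ which is trivial on the maximal ideal but not on the ring of integers.
Since $E/F$ is tame, $\psi_{E}:=\psi\circ\Tr_{E/F}$ has the same property.
The symbols $\Hom$, $\End$, $\GL$ and eigenvalues refer to $E$-linear maps, whereas $\tr$ and $\det_{F}$ denote the trace and the determinant over $F$.

\section{Basic preliminaries}\label{sec:pre}

\subsection{Classical groups and their parabolic subgroups}\label{subsec:groups}
We realize $\bfH$ as the identity component of the isometry group of a nondegenerate symplectic, quadratic, or hermitian space $V$ of dimension $d\geq1$ over $E$.
Writing $X^{\ast}$ for the adjoint of $X$, its Lie algebra is $\mfh=\{X\in\End(V)\mid X^{\ast}=-X\}$.

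Given an $E$-vector space $V_{+}$ of dimension $k$, we form the orthogonal sum
\[
\wV=V_{+}\oplus V\oplus V_{-}
\]
of $V$ and a hyperbolic space with totally isotropic summands $V_{+}$ and $V_{-}$.
Let $\G$ be the corresponding quasi-split classical group, and $G=\G(F)$.
The stabilizers of $V_{+}$ and $V_{-}$ are opposite parabolic subgroups $P=MU$ and $\bar{P}=M\bar{U}$, with $M=\GL(V_{+})\times H$.
We have $\mfg=\mfu\oplus\mfm\oplus\bar{\mfu}$ and $\mfu=\mfu_{1}\oplus\mfu_{2}$, where
\[
\mfu_{1}=\{A-A^{\ast}\mid A\in\Hom(V_{-},V)\}\cong\Hom(V_{-},V),\qquad
\mfu_{2}=\mfg\cap\Hom(V_{-},V_{+}).
\]

\subsection{Norms and Moy--Prasad filtrations}\label{subsec:norms}
We recall the standard description of the Moy--Prasad filtrations by norms.
A \textit{norm} $x=\|\cdot\|_{x}$ on a finite-dimensional $E$-vector space is always ultrametric, with $\|av\|_{x}=|a|\,\|v\|_{x}$.
We use the same symbol for operator norms.
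Any two norms $x$ and $y$ have a common orthogonal basis $(v_{i})$.
For $0\leq a\leq1$, the norm $x^{1-a}y^{a}$ for which the $v_{i}$ are orthogonal of length $\|v_{i}\|_{x}^{1-a}\|v_{i}\|_{y}^{a}$ is independent of this basis (\cite{BT84}).
Since $\|X\|_{x}=\max_{i,j}|X_{ij}|\,\|v_{i}\|_{x}/\|v_{j}\|_{x}$, we have
\begin{equation}\label{eq:convex}
\|X\|_{x^{1-a}y^{a}}\leq\|X\|_{x}^{1-a}\|X\|_{y}^{a}.
\end{equation}
On $V$ or $\wV$, the form attaches to each norm $x$ a dual norm $x^{\sharp}$, and $\|X^{\ast}\|_{x^{\sharp}}=\|X\|_{x}$.
Passing to the dual basis shows that $(x^{1-a}y^{a})^{\sharp}=(x^{\sharp})^{1-a}(y^{\sharp})^{a}$.

Let $J$ be one of $\GL(V_{+})$, $H$, $G$, with Lie algebra $\mfj$.
Let $x$ be a norm on the underlying space, required to be self-dual if $J$ is $H$ or $G$.
We put
\[
\mfj_{x,t}=\{X\in\mfj\mid\|X\|_{x}\leq q^{-t}\}\quad(t\in\R),\qquad
J_{x,t}=\{g\in J\mid\|g-1\|_{x}\leq q^{-t}\}\quad(t>0),
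\]
and define $\mfj_{x,t+}$ and $J_{x,t+}$ (the latter for $t\geq0$) by strict inequalities.
As $x$ varies, these are exactly the Moy--Prasad filtrations at the points of the building, indexed by means of the valuation of $F$ (\cite{BT84, BT87, BL02, Lem09}; see also \cite[Section 10.2]{GV17}).

The Cayley transform $\mfc(X)=(1+\frac{X}{2})(1-\frac{X}{2})^{-1}$ is defined for topologically nilpotent $X$, commutes with conjugation, and maps $\mfj_{x,t}$ bijectively onto $J_{x,t}$ for $t>0$.
For the pairing $\psi(\tr XY)$ on $\mfj$, the annihilator of $\mfj_{x,t}$ is $\mfj_{x,(-t)+}$.
(For $\GL$, use an orthogonal basis; for $H$ and $G$, use in addition the projection $X\mapsto\frac{1}{2}(X-X^{\ast})$.)
If $t>0$ and $\beta\in\mfj$ satisfies $\|\beta\|_{x}<q^{2t}$, then
\[
\psi_{\beta}(g):=\psi\bigl(\tr\beta(g-1)\bigr)
\]
is a character of $J_{x,t}$, and $\psi_{\beta}(\mfc(X))=\psi(\tr\beta X)$ for $X\in\mfj_{x,t}$.
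If $t\leq r<2t$, then $\mfc$ induces an isomorphism $\mfj_{x,t}/\mfj_{x,r+}\cong J_{x,t}/J_{x,r+}$.
Thus the latter group is abelian, and its characters are the $\psi_{\beta}$ with $\|\beta\|_{x}\leq q^{r}$.

\subsection{Depth of representations}

\begin{defn}
The depth of an irreducible smooth representation $\pi$ of $J$ is the infimum of those $r\geq0$ for which $\pi^{J_{x,r+}}\neq0$ for some $x$.
\end{defn}

\begin{prop}[{\cite[Theorem 5.2]{MP94}, \cite[Theorems 3.5 and 5.2]{MP96}}]\label{prop:MP}
Let $\pi$ be an irreducible smooth representation of $J$.
\begin{enumerate}
\item
The infimum defining $\depth(\pi)$ is attained.
\item
Let $s>0$ and $\beta\in\mfj_{x,-s}$.
If $\pi$ contains the character $\psi_{\beta}$ of $J_{x,s}$ and no element of $\beta+\mfj_{x,(-s)+}$ is nilpotent, then $\depth(\pi)=s$.
\item
If $\pi$ is a subquotient of a representation parabolically induced from an irreducible representation $\sigma$, then $\depth(\pi)=\depth(\sigma)$.
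\end{enumerate}
\end{prop}

The next lemma is a form of the well-known existence of fundamental strata (cf.\ \cite{MP94, Ste02}).
We include a proof to make clear that it holds for every odd $p$.

\begin{lem}\label{lem:fund}
Let $\pi$ be an irreducible smooth representation of $H$ of depth $r>0$, and let $t<r<2t$.
If $\pi$ contains the character $\psi_{\alpha}$ of $H_{x,t}$, where $\alpha\in\mfh_{x,-r}$, then $\alpha$ has an eigenvalue of absolute value $q^{r}$.
\end{lem}

\begin{proof}
Otherwise there is $c<q^{r}$ exceeding the absolute values of all eigenvalues.
Then $\|v\|_{w}:=\sup_{i\geq0}c^{-i}\|\alpha^{i}v\|_{x}$ is a norm with $\|\alpha\|_{w}\leq c$.
As $\alpha^{\ast}=-\alpha$, the same bound holds for $w^{\sharp}$, and hence, by \eqref{eq:convex}, for the self-dual norm $y=w^{1/2}(w^{\sharp})^{1/2}$.
Put $x'=x^{1-a}y^{a}$, with $a>0$ so small that $H_{x',(r+t)/2}\subset H_{x,t}$.
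By \eqref{eq:convex} again, $\|\alpha\|_{x'}\leq q^{r'}$ for some $r'$ with $\frac{r+t}{2}\leq r'<r$.
Then $\psi_{\alpha}$ is trivial on $H_{x',r'+}$, so $\depth(\pi)\leq r'$, a contradiction.
\end{proof}

\subsection{Depth of $L$-parameters}
Let $I_{F}^{\bullet}$ be the upper ramification filtration.
Since $E/F$ is tame, $I_{F}^{t}=I_{E}^{et}$ for $t>0$.

\begin{defn}
The \textit{slopes} of an $N$-dimensional representation $\xi$ of $W_{E}\times\SL_{2}(\C)$ are the numbers $r_{1},\ldots,r_{N}\geq0$ such that $\dim\xi^{I_{F}^{t}}=\#\{i\mid r_{i}<t\}$ for all $t>0$.
We put $\depth(\xi)=\max_{i}r_{i}$.
\end{defn}

We view an $L$-parameter $\phi$ of $\bfH$ as a representation of $W_{E}\times\SL_{2}(\C)$ through the standard representation.
This is faithful on the dual group, so $\depth(\phi)$ is the usual depth, namely the least $r\geq0$ such that $\phi$ is trivial on $I_{F}^{r+}$.

An irreducible representation has only one slope.
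If two irreducible representations have distinct slopes, then every slope of their tensor product is the larger of the two.
The Swan conductor $\Sw(\xi)=e\sum_{i}r_{i}$ is an integer.
If all slopes of $\xi$ are positive, then $\xi$ and $\xi^{\vee}$ have trivial $L$-factors, and \cite[(3.4)]{Tat79} gives, for our choice of $\psi$,
\begin{equation}\label{eq:swan}
\gamma(z,\xi,\psi_{E})\,\gamma(-z,\xi^{\vee},\psi_{E}^{-1})=q_{E}^{\Sw(\xi)}=\prod_{i}q^{[E:F]r_{i}}.
\end{equation}

\begin{thm}[{\cite[2.3.6]{Yu09}, \cite[Proposition 4.5]{ABPS16}}]\label{thm:GL}
An irreducible smooth representation of $\GL_{k}(E)$ has the same depth as its $L$-parameter.
\end{thm}

Note that, in our normalization, both depths are the usual ones over $E$ divided by $e$.

\subsection{Arthur's theory and the Plancherel measure}
We choose Haar measures on $\mfu$ and $\bar{\mfu}$ which are dual to each other for $\psi(\tr XY)$.
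Thus $\vol(L)\vol(L^{\perp})=1$ for every lattice $L\subset\bar{\mfu}$ with annihilator $L^{\perp}\subset\mfu$.
On $\mfu$ and $\bar{\mfu}$ we have $X^{3}=0$, so $\mfc=\exp$ carries these measures to Haar measures on $U$ and $\bar{U}$.

Let $\sigma=\rho\boxtimes\pi$ be an irreducible smooth representation of $M$.
For $z\in\C$ put $\sigma_{z}=\rho\lvert\det_{F}\rvert^{z}\boxtimes\pi$.
The standard intertwining operators between the normalized inductions $\nInd_{P}^{G}\sigma_{z}$ and $\nInd_{\bar{P}}^{G}\sigma_{z}$ are
\[
(\mcJ_{\bar{P}|P}f)(g)=\int_{\bar{U}}f(\bar{u}g)\,d\bar{u},\qquad
(\mcJ_{P|\bar{P}}\Phi)(g)=\int_{U}\Phi(ug)\,du.
\]
They converge for $\operatorname{Re}z\gg0$ and $\operatorname{Re}z\ll0$ respectively, and continue rationally in $q^{z}$.
The \textit{Plancherel measure} is the rational function defined by
\[
\mcJ_{P|\bar{P}}\circ\mcJ_{\bar{P}|P}=\mu(z,\sigma)^{-1}
\]
(see \cite[IV.1 and IV.3]{Wal03}).

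Arthur and Mok normalize these operators by the local factors of $L$-parameters and prove that the normalized operators are multiplicative.
For the pair $(P,\bar{P})$ this reads as follows (see also \cite[Appendix A]{GI16}):

\begin{thm}[{\cite[Proposition 2.3.1]{Art13}, \cite[Proposition 3.3.1]{Mok15}}]\label{thm:Arthur}
Let $\rho$ be an irreducible unitary supercuspidal representation of $\GL(V_{+})$ with $L$-parameter $\tau$.
There is a nonzero meromorphic function $c_{\rho}(z)$ such that, for every tempered $L$-parameter $\phi$ of $\bfH$ and every $\pi\in\Pi_{\phi}^{\bfH}$,
\[
\mu(z,\rho\boxtimes\pi)=c_{\rho}(z)\,\gamma(z,\tau\otimes\phi^{\vee},\psi_{E})\,\gamma(-z,\tau^{\vee}\otimes\phi,\psi_{E}^{-1}).
\]
\end{thm}

The function $c_{\rho}$ is made of exterior square, symmetric square, or Asai $\gamma$-factors of $\tau$, but we will not need its value.
For $\SO_{2n}$, parameters and representations are taken up to the outer automorphism, which changes neither depth.

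The only other property of $L$-packets which we use is that they are built from discrete packets by parabolic induction and the Langlands classification.
In particular, let $\pi_{0}$ be a constituent of the normalized induction of the trivial character of a Borel subgroup of $H$.
Its parameter is the tempered parameter $\phi_{0}\colon w\mapsto1\rtimes w$.
All slopes of $\phi_{0}$ vanish because $\bfH$ splits over a tame extension, and $\depth(\pi_{0})=0$ by Proposition \ref{prop:MP} (3).
The pair $(\pi_{0},\phi_{0})$ will serve to cancel $c_{\rho}$.

\section{The Plancherel measure as a determinant}\label{sec:det}

We fix a norm on $V_{+}$ and a self-dual norm on $V$.
We give $V_{-}$ the dual norm, and $\wV$ the maximum of the three norms.
This norm is self-dual, and we omit it from the notation.
The norm of an endomorphism of $\wV$ is the maximum of the norms of its blocks, so that $\mfg_{t}=\mfu_{t}\oplus\mfm_{t}\oplus\bar{\mfu}_{t}$ with the induced filtrations.

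We also fix $t>0$ and put $K=G_{t}$.
This group has the Iwahori decomposition $K=(K\cap U)(K\cap M)(K\cap\bar{U})$.
For $\beta\in\mfm$, we consider the operator
\[
S(A)=\beta A-A\beta\qquad\text{on }\Hom(V_{-},V_{+}\oplus V).
\]
Restriction to $V_{-}$ embeds $\mfu$ in this space, and carries $\ad\beta$ to $S$.
In this section we assume that
\begin{equation}\label{eq:hyp}
\|\beta\|<q^{2t}\qquad\text{and}\qquad\|S(A)\|\geq q^{t}\|A\|\quad\text{for all $A$}.
\end{equation}
The first condition makes $\psi_{\beta}$ a character of $K$, which is trivial on $K\cap U$ and $K\cap\bar{U}$.
The second implies that $\ad\beta$ is invertible on $\mfu$, and it has the following consequence.

\begin{lem}\label{lem:graph}
Let $g=mu$ with $m\in M$ and $u\in U$.
Suppose that $gYg^{-1}\in\beta+\mfm_{(-t)+}+\bar{\mfu}$ for some $Y\in\beta+\mfg_{(-t)+}$.
Then $u$ normalizes $K$.
\end{lem}

\begin{proof}
With respect to $\wV=(V_{+}\oplus V)\oplus V_{-}$, write $\beta=\beta_{1}\oplus\beta_{2}$ and $Y-\beta=(Y_{ij})_{i,j=1,2}$.
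Since $\|Y_{ij}\|<q^{t}$ and $\|S^{-1}\|\leq q^{-t}$, the map
\[
A\mapsto S^{-1}(AY_{21}A+AY_{22}-Y_{11}A-Y_{12})
\]
is a contraction of the ball $\|A\|\leq1$.
Let $A$ be its fixed point, and put $\kappa=(1,-A)\colon\wV\to V_{+}\oplus V$.
The fixed point equation says that $\kappa Y=c_{1}\kappa$, where $c_{1}=\beta_{1}+Y_{11}-AY_{21}$.
By assumption $gYg^{-1}$ stabilizes $V_{-}$; let $c_{2}$ be its restriction to $V_{-}$.
Then $\|c_{i}-\beta_{i}\|<q^{t}$ for $i=1,2$.

The map $B=\kappa g^{-1}|_{V_{-}}$ satisfies $c_{1}B=Bc_{2}$, that is,
\[
S(B)=(\beta_{1}-c_{1})B-B(\beta_{2}-c_{2}).
\]
If $B\neq0$, this gives $\|S(B)\|<q^{t}\|B\|$, contrary to \eqref{eq:hyp}.
Hence $\kappa$ kills $g^{-1}V_{-}=u^{-1}V_{-}$, which means that $u^{-1}=1+A$ on $V_{-}$.
As $u^{-1}\in U$ preserves the form, it follows that $u^{-1}=1+A-A_{V}^{\ast}$, where $A_{V}$ is the component of $A$ in $\Hom(V_{-},V)$.
Thus $\|u^{-1}\|\leq1$ and $\|u\|=\|(u^{-1})^{\ast}\|\leq1$, so $u$ normalizes $K$.
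\end{proof}

The following proposition is the core of the proof.

\begin{prop}\label{prop:det}
Assume \eqref{eq:hyp}.
If an irreducible smooth representation $\sigma$ of $M$ contains the character $\psi_{\beta}$ of $K\cap M$, then
\[
\mu(z,\sigma)=\bigl|{\det}_{F}(\ad\beta\mid\mfu)\bigr|.
\]
\end{prop}

\begin{proof}
Let $v\neq0$ be a $\psi_{\beta}$-eigenvector of $K\cap M$ in $\sigma$.
Let $f=f_{z}\in\nInd_{P}^{G}\sigma_{z}$ be the function supported on $PK$ such that $f(h)=\psi_{\beta}(h)v$ for $h\in K$.
It is well defined by the Iwahori decomposition, and it depends holomorphically on $z$.
Both $f$ and $\Phi:=\mcJ_{\bar{P}|P}f$ transform by $\psi_{\beta}$ under right translation by $K$.
Put
\[
\Omega=\{u\in U\mid u\beta u^{-1}-\beta\in\mfu_{(-t)+}\}.
\]
We claim that, for $u\in U$,
\begin{equation}\label{eq:Phi}
\Phi(u)=
\begin{cases}
\vol(\bar{\mfu}_{t})\,v&\text{if }u\in\Omega,\\
0&\text{otherwise}.
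\end{cases}
\end{equation}
By analytic continuation, it is enough to prove this for $\operatorname{Re}z\gg0$.

Suppose first that $u$ normalizes $K$.
For $\bar{u}\in\bar{U}$, the value $f(\bar{u}u)=f(u^{-1}\bar{u}u)$ is zero unless $\bar{u}$ lies in $\bar{U}\cap uPKu^{-1}=\bar{U}\cap PK=\bar{U}\cap K$.
Therefore
\[
\Phi(u)=\int_{\bar{U}\cap K}\psi_{\beta}(u^{-1}\bar{u}u)\,d\bar{u}\cdot v
=\int_{\bar{\mfu}_{t}}\psi\bigl(\tr(u\beta u^{-1}-\beta)X\bigr)\,dX\cdot v,
\]
where we used that $\tr\beta X=0$ for $X\in\bar{\mfu}$.
Since $u\beta u^{-1}-\beta\in\mfu$, this is \eqref{eq:Phi}.

Suppose next that $u$ does not normalize $K$.
Then $u\notin\Omega$, for otherwise Lemma \ref{lem:graph} would apply to $g=u^{-1}$ and $Y=u\beta u^{-1}$.
So we have to show that $\Phi(u)=0$.
Assume the contrary, and let $\pr$ be the projection of $\sigma$ onto its $(K\cap M,\psi_{\beta})$-isotypic part.
As $\sigma$ is irreducible, the vectors $\Phi(mu)$ with $m\in M$ span $\sigma$.
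Hence $\pr\Phi(g)\neq0$ for some $g=mu$.
Let $X\in(\mfm_{t}+\bar{\mfu})\cap g\mfg_{t}g^{-1}$, with component $X_{\mfm}$ in $\mfm_{t}$.
Then $\mfc(X)$ lies both in $\mfc(X_{\mfm})\bar{U}$ and in $gKg^{-1}$.
The left and right transformation laws of $\Phi$ give
\[
\psi(\tr\beta X)\pr\Phi(g)=\pr\Phi\bigl(\mfc(X)g\bigr)=\psi(\tr g\beta g^{-1}X)\pr\Phi(g).
\]
Thus $g\beta g^{-1}-\beta$ belongs to the annihilator of $(\mfm_{t}+\bar{\mfu})\cap g\mfg_{t}g^{-1}$, which is
\[
(\mfm_{(-t)+}+\bar{\mfu})+g\mfg_{(-t)+}g^{-1}.
\]
This is the assumption of Lemma \ref{lem:graph}, so $u$ normalizes $K$, a contradiction.
We have proved \eqref{eq:Phi}.

Now take $\operatorname{Re}z\ll0$.
Evaluating $\mcJ_{P|\bar{P}}\Phi=\mu(z,\sigma)^{-1}f$ at $1$, we obtain
\[
\mu(z,\sigma)^{-1}=\vol(\bar{\mfu}_{t})\vol(\Omega).
\]
For $u=\exp(X_{1}+X_{2})$ with $X_{i}\in\mfu_{i}$, the components of $u\beta u^{-1}-\beta$ in $\mfu_{1}$ and $\mfu_{2}$ are
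\[
[X_{1},\beta]\qquad\text{and}\qquad[X_{2},\beta]+\tfrac{1}{2}[X_{1},[X_{1},\beta]].
\]
Integrating first over $X_{2}$ and then over $X_{1}$, we find
\[
\vol(\Omega)=\vol(\mfu_{(-t)+})\,\bigl|{\det}_{F}(\ad\beta\mid\mfu)\bigr|^{-1}.
\]
Since $\vol(\bar{\mfu}_{t})\vol(\mfu_{(-t)+})=1$, the proposition follows.
\end{proof}

\section{Evaluation of the depth in an $L$-packet}\label{sec:eval}

\subsection{Auxiliary representations of general linear groups}\label{subsec:aux}
Let $r>0$, and put $t=\frac{2}{3}r$.
Let $s=\frac{n}{k}$ be a rational number in lowest terms such that
\begin{equation}\label{eq:s}
\text{$k>0$ is odd}\qquad\text{and}\qquad0<d(r-s)<r-t.
\end{equation}
Then $t<s<r<2t$.
Since $k$ is prime to $e$, the field $V_{+}:=E(\varpi^{1/k})$ has degree $k$ over $E$.
We use the absolute value as a norm on $V_{+}$, and let $b_{0}\in\End(V_{+})$ be multiplication by $\varpi^{-n/k}$.
It multiplies the norm of every vector by $q^{s}$.

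\begin{lem}\label{lem:rho}
There are an irreducible unitary supercuspidal representation $\rho$ of $\GL(V_{+})$ and an element $b\in\End(V_{+})$ with $\|b-b_{0}\|<q^{s}$ such that
\begin{itemize}
\item $\rho$ contains the character $\psi_{2b}$ of $\GL(V_{+})_{t}$, and
\item the $L$-parameter $\tau$ of $\rho$ is irreducible of slope $s$.
\end{itemize}
\end{lem}

\begin{proof}
The compact induction of the character $\psi_{2b_{0}}$ of $\GL(V_{+})_{s}$ is finitely generated, so it has an irreducible quotient $\rho$.
Every $X$ with $\|X-2b_{0}\|<q^{s}$ is invertible.
Hence $\depth(\rho)=s$ by Proposition \ref{prop:MP} (2).
By Theorem \ref{thm:GL}, $\tau|_{W_{E}}$ has an irreducible constituent of slope $s$, say of dimension $k'$.
Its Swan conductor $ek'n/k$ is an integer, so $k'=k$.
Thus $\tau|_{W_{E}}$ is irreducible and $\rho$ is supercuspidal.
After an unramified twist, $\rho$ is unitary.

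The abelian group $\GL(V_{+})_{t}/\GL(V_{+})_{s+}$ acts on the $\psi_{2b_{0}}$-eigenspace of $\rho$, so this space contains a character $\psi_{2b}$ of $\GL(V_{+})_{t}$.
As it agrees with $\psi_{2b_{0}}$ on $\GL(V_{+})_{s}$, we have $\|b-b_{0}\|<q^{s}$.
\end{proof}

\begin{lem}\label{lem:mu}
Let $\rho$ be as in Lemma $\ref{lem:rho}$.
There is a constant $D>0$ with the following property.
Let $\pi$ be an irreducible smooth representation of $H$ containing the character $\psi_{\alpha}$ of $H_{x,t}$, for some self-dual norm $x$ and some $\alpha\in\mfh_{x,-r}$.
If none of the eigenvalues $\lambda_{1},\ldots,\lambda_{d}$ of $\alpha$ has absolute value $q^{s}$, then
\[
\mu(z,\rho\boxtimes\pi)=D\prod_{j=1}^{d}\max\{q^{s},|\lambda_{j}|\}^{k[E:F]}.
\]
\end{lem}

\begin{proof}
We use the norm $x$ on $V$ in the setting of Section \ref{sec:det}.
Put $b'=-b^{\ast}\in\End(V_{-})$ and $\beta=b\oplus\alpha\oplus b'\in\mfm$.
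Then $\|\beta\|\leq q^{r}<q^{2t}$, and the restriction of $\psi_{\beta}$ to $K\cap M=\GL(V_{+})_{t}\times H_{x,t}$ is $\psi_{2b}\boxtimes\psi_{\alpha}$.
So $\rho\boxtimes\pi$ contains $\psi_{\beta}$.
From $\|b-b_{0}\|<q^{s}$ we get $\|b^{\pm1}\|=\|b'^{\pm1}\|=q^{\pm s}$.
In particular $\|Ab'\|=q^{s}\|A\|$ for every linear map $A\colon V_{-}\to\wV$, and all eigenvalues of $b'$ have absolute value $q^{s}$.
We check the second condition of \eqref{eq:hyp} on each of the two $S$-stable summands.

Let $A\in\Hom(V_{-},V_{+})$.
Since $k$ is odd, both $b^{k}-\varpi^{-n}$ and $b'^{k}+\varpi^{-n}$ have norm less than $q^{n}=q^{ks}$.
As $|2|=1$, it follows that $b^{k}A-Ab'^{k}$ has norm $\|2\varpi^{-n}A\|=q^{ks}\|A\|$.
On the other hand,
\[
b^{k}A-Ab'^{k}=\sum_{l=0}^{k-1}b^{l}\,S(A)\,b'^{\,k-1-l}
\]
has norm at most $q^{(k-1)s}\|S(A)\|$.
Hence $\|S(A)\|\geq q^{s}\|A\|\geq q^{t}\|A\|$.

Let $A\in\Hom(V_{-},V)$, and let $\chi(T)=\sum_{i=0}^{d}a_{i}T^{i}$ be the characteristic polynomial of $\alpha$.
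Since no root has absolute value $q^{s}$, exactly one of the numbers $|a_{i}|q^{is}$ is maximal.
Thus $\|A\chi(b')\|=\max_{i}|a_{i}|q^{is}\|A\|\geq q^{ds}\|A\|$.
On the other hand, $|a_{i}|\leq q^{(d-i)r}$, so
\[
-A\chi(b')=\chi(\alpha)A-A\chi(b')=\sum_{i=1}^{d}a_{i}\sum_{l=0}^{i-1}\alpha^{l}\,S(A)\,b'^{\,i-1-l}
\]
has norm at most $q^{(d-1)r}\|S(A)\|$.
Hence $\|S(A)\|\geq q^{r-d(r-s)}\|A\|\geq q^{t}\|A\|$ by \eqref{eq:s}.

Proposition \ref{prop:det} therefore applies.
The number $D:=|{\det}_{F}(\ad\beta\mid\mfu_{2})|$ depends only on $b$.
The eigenvalues of $\ad\beta$ on $\mfu_{1}\cong\Hom(V_{-},V)$ are the $\lambda_{j}-\nu$, where $\nu$ runs over the $k$ eigenvalues of $b'$.
Since $|\lambda_{j}-\nu|=\max\{q^{s},|\lambda_{j}|\}$, we get the formula.
\end{proof}

\subsection{Comparison of slopes and eigenvalues}

\begin{thm}\label{thm:main}
If $\phi$ is a tempered $L$-parameter of $\bfH$ and $\pi\in\Pi_{\phi}^{\bfH}$, then $\depth(\pi)=\depth(\phi)$.
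\end{thm}

\begin{proof}
Let $r$ be any positive number with $r\geq\depth(\pi)$, and put $t=\frac{2}{3}r$.
By Proposition \ref{prop:MP} (1), we have $\pi^{H_{x,r+}}\neq0$ for some $x$.
The abelian group $H_{x,t}/H_{x,r+}$ acts on this space, so $\pi$ contains a character $\psi_{\alpha}$ of $H_{x,t}$ with $\alpha\in\mfh_{x,-r}$.
Let $\lambda_{1},\ldots,\lambda_{d}$ be the eigenvalues of $\alpha$, and $r_{1},\ldots,r_{N}$ the slopes of $\phi$.

Take $s$ as in \eqref{eq:s}, with $s\neq r_{i}$ and $q^{s}\neq|\lambda_{j}|$ for all $i$ and $j$.
Such $s$ exist arbitrarily close to $r$.
Let $\rho$ and $\tau$ be as in Lemma \ref{lem:rho}.
The slopes of $\tau\otimes\phi^{\vee}$ are the numbers $\max\{s,r_{i}\}$, each repeated $k$ times.
By Theorem \ref{thm:Arthur}, \eqref{eq:swan}, and Lemma \ref{lem:mu},
\[
c_{\rho}(z)\prod_{i=1}^{N}\max\{q^{s},q^{r_{i}}\}^{k[E:F]}
=\mu(z,\rho\boxtimes\pi)
=D\prod_{j=1}^{d}\max\{q^{s},|\lambda_{j}|\}^{k[E:F]}.
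\]
The depth zero representation $\pi_{0}$ contains the trivial character of some $H_{x_{0},t}$.
So the same identity holds for $(\pi_{0},\phi_{0})$, with the same $c_{\rho}(z)$ and $D$, and with all $r_{i}$ and $\lambda_{j}$ replaced by $0$.
Dividing one identity by the other, we obtain
\begin{equation}\label{eq:key}
\prod_{i=1}^{N}\max\{1,q^{r_{i}-s}\}=\prod_{j=1}^{d}\max\{1,|\lambda_{j}|q^{-s}\}.
\end{equation}

Since $|\lambda_{j}|\leq q^{r}$, the right-hand side tends to $1$ as $s\to r$.
Hence $r_{i}\leq r$ for all $i$.
As $r$ was any positive number with $r\geq\depth(\pi)$, we conclude that $\depth(\phi)\leq\depth(\pi)$.
This settles the case where $\depth(\pi)=0$.

If $\depth(\pi)>0$, we take $r=\depth(\pi)$.
By Lemma \ref{lem:fund}, some $|\lambda_{j}|$ equals $q^{r}$, so the right-hand side of \eqref{eq:key} is greater than $1$.
Hence $\depth(\phi)>s$, and letting $s\to r$ gives $\depth(\phi)\geq\depth(\pi)$.
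\end{proof}

\begin{rem}
For $r=\depth(\pi)>0$ and $s$ close to $r$, the identity \eqref{eq:key} also shows that the multiplicity of $r$ as a slope of $\phi$ is the number of eigenvalues of $\alpha$ of absolute value $q^{r}$.
\end{rem}

The passage to nontempered parameters is formal, and is the same as in \cite{Oi23}.

\begin{thm}\label{thm:main-non-temp}
If $\phi$ is any $L$-parameter of $\bfH$ and $\pi\in\Pi_{\phi}^{\bfH}$, then $\depth(\pi)=\depth(\phi)$.
In particular, Theorem $\ref{thm:Oi}$ holds for every odd $p$.
\end{thm}

\begin{proof}
By the definition of nontempered packets, $\pi$ is the Langlands quotient of a representation induced from $\rho_{1}\boxtimes\cdots\boxtimes\rho_{m}\boxtimes\pi'$.
Here $\rho_{i}$ is an essentially tempered representation of some $\GL_{k_{i}}(E)$, and $\pi'$ is a tempered representation of a quasi-split classical group of the same type as $\bfH$, possibly trivial.
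If $\tau_{i}$ and $\phi'$ are their parameters, then $\phi$ is the direct sum of $\phi'$, the $\tau_{i}$, and the (conjugate) duals of the $\tau_{i}$.
Passing to the (conjugate) dual does not change slopes.
By Proposition \ref{prop:MP} (3) and Theorems \ref{thm:GL} and \ref{thm:main}, we get
\begin{align*}
\depth(\pi)
&=\max\{\depth(\rho_{1}),\ldots,\depth(\rho_{m}),\depth(\pi')\}\\
&=\max\{\depth(\tau_{1}),\ldots,\depth(\tau_{m}),\depth(\phi')\}=\depth(\phi).\qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{ABPS16}

\bibitem[Art13]{Art13}
J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ., vol.~61, 2013.

\bibitem[ABPS16]{ABPS16}
A.-M. Aubert, P.~Baum, R.~Plymen, and M.~Solleveld, \emph{The local Langlands correspondence for inner forms of $\mathrm{SL}_{n}$}, Res. Math. Sci. \textbf{3} (2016), Paper No.~32.

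\bibitem[BHS18]{BHS18}
C.~Blondel, G.~Henniart, and S.~Stevens, \emph{Jordan blocks of cuspidal representations of symplectic groups}, Algebra Number Theory \textbf{12} (2018), 2327--2386.

\bibitem[BL02]{BL02}
P.~Broussous and B.~Lemaire, \emph{Building of $\mathrm{GL}(m,D)$ and centralizers}, Transform. Groups \textbf{7} (2002), 15--50.

\bibitem[BT84]{BT84}
F.~Bruhat and J.~Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local}, Bull. Soc. Math. France \textbf{112} (1984), 259--301.

\bibitem[BT87]{BT87}
F.~Bruhat and J.~Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local. II. Groupes unitaires}, Bull. Soc. Math. France \textbf{115} (1987), 141--195.

\bibitem[BH17]{BH17}
C.~J. Bushnell and G.~Henniart, \emph{Higher ramification and the local Langlands correspondence}, Ann. of Math. (2) \textbf{185} (2017), 919--955.

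\bibitem[BHK98]{BHK98}
C.~J. Bushnell, G.~Henniart, and P.~C. Kutzko, \emph{Local Rankin--Selberg convolutions for $\mathrm{GL}_{n}$: explicit conductor formula}, J. Amer. Math. Soc. \textbf{11} (1998), 703--730.

\bibitem[BK93]{BK93}
C.~J. Bushnell and P.~C. Kutzko, \emph{The admissible dual of $\mathrm{GL}(N)$ via compact open subgroups}, Ann. of Math. Stud., vol.~129, 1993.

\bibitem[CDT25]{CDT25}
T.-H. Chen, S.~DeBacker, and C.-C. Tsai, \emph{Langlands parameters for Moy--Prasad types}, preprint, arXiv:2509.07780.

\bibitem[CF26]{CF26}
S.~Cotner and T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, preprint, arXiv:2609.16387.

\bibitem[GI16]{GI16}
W.~T. Gan and A.~Ichino, \emph{The Gross--Prasad conjecture and local theta correspondence}, Invent. Math. \textbf{206} (2016), 705--799.

\bibitem[GV17]{GV17}
R.~Ganapathy and S.~Varma, \emph{On the local Langlands correspondence for split classical groups over local function fields}, J. Inst. Math. Jussieu \textbf{16} (2017), 987--1074.

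\bibitem[GR10]{GR10}
B.~H. Gross and M.~Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. \textbf{154} (2010), 431--508.

\bibitem[Lap20]{Lap20}
E.~Lapid, \emph{On an inequality of Bushnell--Henniart for Rankin--Selberg conductors}, arXiv:2008.09489.

\bibitem[Lem09]{Lem09}
B.~Lemaire, \emph{Comparison of lattice filtrations and Moy--Prasad filtrations for classical groups}, J. Lie Theory \textbf{19} (2009), 29--54.

\bibitem[LS20]{LS20}
J.~Lust and S.~Stevens, \emph{On depth zero $L$-packets for classical groups}, Proc. Lond. Math. Soc. (3) \textbf{121} (2020); arXiv:1611.08421.

\bibitem[Mok15]{Mok15}
C.~P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015), no.~1108.

\bibitem[MP94]{MP94}
A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.

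\bibitem[MP96]{MP96}
A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996), 98--121.

\bibitem[Oi23]{Oi23}
M.~Oi, \emph{Depth-preserving property of the local Langlands correspondence for quasi-split classical groups in large residual characteristic}, Manuscripta Math. \textbf{171} (2023); arXiv:1804.10901.

\bibitem[Ste02]{Ste02}
S.~Stevens, \emph{Semisimple strata for $p$-adic classical groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 423--435.

\bibitem[Tat79]{Tat79}
J.~Tate, \emph{Number theoretic background}, Automorphic forms, representations and $L$-functions, Part 2, Proc. Sympos. Pure Math., vol.~33, 1979, pp.~3--26.

\bibitem[Wal03]{Wal03}
J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

\bibitem[Yu09]{Yu09}
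J.-K. Yu, \emph{Bruhat--Tits theory and buildings}, Ottawa lectures on admissible representations of reductive $p$-adic groups, Fields Inst. Monogr., vol.~26, 2009, pp.~53--77.

\end{thebibliography}

\end{document}
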